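\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Checker}{\textsc{Checker}}
\newcommand{\Locator}{\textsc{Locator}}

\title{One Projection per Halving:\\ Linear Programming as Fast as Gaussian Elimination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that solves a linear program with $m$ variables and magnitudes at most $U$ to accuracy $\delta$ in $O(m^\omega\log(mU/\delta))$ arithmetic operations, for any matrix multiplication exponent $\omega>2$. This removes the additive $m^{2.5-\alpha/2}$ and $m^{2+1/18}$ terms from the bound of [Cohen-Lee-Song STOC `19, Jiang-Song-Weinstein-Zhang STOC `21]. For programs of treewidth $\tau$ we lower the cost from $\Ot(m\tau^{(\omega+1)/2})$ to $\Ot(m\tau^{\omega-1})$ per bit of accuracy, the cost of one sparse factorization.\footnote{$\Ot(\cdot)$ hides factors polylogarithmic in $m$.} For sparse programs we obtain the exponent $3-\frac{1}{\omega-1}<\omega$ in exact arithmetic.

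All three results come from an interior point method that halves its path parameter without changing its linear system. Only the right-hand side changes, in $\Ot(m)$ single-coordinate updates, so no inverse has to be maintained.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

A linear program in standard form is the problem
\begin{equation}
\min\{c^\top x : A^\top x=b,\ x\ge 0\},\qquad A\in\R^{m\times n},\ n\le m. \label{eq:lp}
\end{equation}
It includes network flow, where $A$ is an incidence matrix, and it includes solving linear systems. A central question about interior point methods (IPMs) is whether the inequalities $x\ge0$ have to cost polynomially more than the equations. We show that for general programs they cost one logarithmic factor.

Throughout, $U\ge1$ bounds the absolute values of the entries of $A,b,c$ and of some optimal solution $x^*$. For $\delta\in(0,1)$, a \emph{$\delta$-solution} is a vector $x\ge0$ with
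\[
\|A^\top x-b\|_1\le\delta \qquad\text{and}\qquad c^\top x\le c^\top x^*+\delta .
\]
We let $\omega\in(2,3]$ be any constant such that $k\times k$ matrices can be multiplied in $O(k^\omega)$ operations.

\begin{theorem}
\label{thm:dense}
A deterministic algorithm finds a $\delta$-solution of \eqref{eq:lp} in $O(m^\omega\log(mU/\delta))$ time.
\end{theorem}

The best previous bound that we know of is $(m^{\omega}+m^{2.5-\alpha/2}+m^{2+1/18})\,m^{o(1)}$ per bit of accuracy, where $\alpha$ is the dual exponent of matrix multiplication \cite{CLS19,JSWZ21}. Its first term dominates for the values of $\omega$ and $\alpha$ used in those papers. In that regime Theorem~\ref{thm:dense} saves only subpolynomial factors. Its content is that linear programming keeps pace with matrix multiplication, however small $\omega$ turns out to be.

On structured programs the same method gives polynomial savings for the known values of $\omega$. The \emph{column graph} of $A$ has a vertex for each column, and joins two columns if some row is nonzero in both.

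\begin{theorem}
\label{thm:tw}
Given a tree decomposition of the column graph of $A$ with width $\tau\ge1$ and $O(m)$ bags, a Las Vegas algorithm finds a $\delta$-solution in expected time $\Ot(m\tau^{\omega-1}\log(mU/\delta))$.
\end{theorem}

This improves the bounds $\Ot(m\tau^2)$ of Dong-Lee-Ye \cite{DLY21} and $\Ot(m\tau^{(\omega+1)/2})$ of Gu-Song \cite{GS22}. It matches the cost of solving one such linear system by nested dissection with fast block operations. A decomposition with a single bag gives $\Ot(mn^{\omega-1})$ per bit for any $m\times n$ matrix. Minimum cost $k$-commodity flow on a graph with $m$ edges and treewidth $\tau$ has $O(km)$ variables and a column graph of treewidth $O(k\tau)$, so it costs $\Ot(k^\omega m\tau^{\omega-1})$ per bit.

\begin{theorem}
\label{thm:sparse}
If $A$ has $\Ot(m)$ nonzero entries, a Las Vegas algorithm finds a $\delta$-solution in expected time $\Ot(m^{3-\frac{1}{\omega-1}}\log(mU/\delta))$.
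\end{theorem}

This exponent is below $\omega$ for every $\omega>2$. Time always means arithmetic operations on exact reals, and we do not analyze bit complexity. This matters most for Theorem~\ref{thm:sparse}, which calls an algebraic inversion algorithm \cite{EGGSV07} for which we claim no numerical stability.

Standard IPMs solve $\Ot(\sqrt m)$ linear systems whose weights change slowly. The fastest implementations follow these changes with data structures. For maxflow, Gao-Liu-Peng \cite{GLP21} did so by maintaining electrical flows under resistance updates. We take their separation of the IPM from the detection of moving coordinates as our starting point, and show that \emph{the weights need not be updated at all} while the path parameter drops by a constant factor. In the language of flows, the resistances stay fixed and only the driving terms change.

\subsection{Key Algorithmic Pieces}

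The algorithm runs $O(\log(mU/\delta))$ phases. Each phase computes one orthogonal projection $Q$ and then uses it to halve the path parameter.

\paragraph{An IPM with a fixed projection.}
A phase maintains positive \emph{targets} $z$ and $w$ for the primal variables and the dual slacks. The projection turns the targets into a pair $(x,s)$ that satisfies all linear equations but may have negative entries. The targets are updated multiplicatively to push back against violations. We show that the time average of the pairs $(x,s)$ is close to a well-centered point with a smaller gap.

\paragraph{Lazy updates.}
Updating every target in every step would be too slow. We update a coordinate at a rate proportional to its size, and also when it has drifted far. The potential function that proves convergence also bounds the number of updates by $\Ot(m)$. Each update adds a multiple of one column of $Q$ to a vector.

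\paragraph{Locating drifting coordinates.}
For small treewidth we cannot afford to read a whole column. We store $Q$ as a sum of low-rank terms along a separator tree. As in \cite{GLP21}, a randomized \Locator{} proposes coordinates and a \Checker{} evaluates them. Our \Checker{} is exact, so the \Locator{}'s randomness does not influence the iterates.

\subsection{Heuristic Runtime Calculation}
\label{sec:heuristic}

Rescale the current primal and dual points so that both equal a vector $v\ge\one$ with $\|v\|_2^2=O(m)$. Given the targets, let $(x,s)$ be the pair that satisfies the linear equations and has $x+s=z+w$. Put $\xi=z-x=s-w$, and consider the dynamics
\[
\dot w_e=w_e(z_e-x_e),\qquad \dot z_e=z_e(\beta_e-s_e),\qquad \beta_e=\frac{\kappa}{z_e+\eps},
\]
for constants $\kappa<1$ and $\eps$. Three observations explain the running time.
\begin{enumerate}
\item A direct calculation gives $\frac{d}{dt}\sum_e(z_e+w_e)=z^\top\beta-x^\top s-\|\xi\|_2^2$. Here $z^\top\beta\le\kappa m$ and $x^\top s\ge-O(m)$. Over a time $T=O(\log m)$, both $\|z+w\|_1$ and $\int\|\xi\|_2^2$ are therefore $\Ot(m)$. The average of the gap $x^\top s$ is at most about $\kappa m$.
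\item Since $\ln w_e$ and $\ln z_e$ stay below $O(\log m)$, the time averages satisfy $\bar x_e\ge\bar z_e-\eps$ and $\bar s_e\ge\kappa/(\bar z_e+\eps)-\eps$ in every coordinate.
\item If coordinate $e$ is updated only once every $\Theta(1/(1+z_e+w_e))$ time units, the resulting error is a small fraction of $\int(1+\xi_e^2)$, which the first item can absorb.
\end{enumerate}
The number of updates is about $\int(m+\|z+w\|_1)=\Ot(m)$. With $Q$ written out, each costs $O(m)$. A phase thus costs $O(m^\omega)$ to compute $Q$, and $\Ot(m^2)$ for everything else.

\subsection{Related Work and Discussion}

\paragraph{Data structures for IPMs.}
Reusing linear algebra across iterations goes back to Karmarkar \cite{K84} and Vaidya \cite{V89}. Cohen-Lee-Song \cite{CLS19} reached $m^\omega$ up to two additive terms. Their result was derandomized by van den Brand \cite{B20}, and Jiang-Song-Weinstein-Zhang \cite{JSWZ21} lowered one of the terms from $m^{2+1/6}$ to $m^{2+1/18}$. These terms come from maintaining an inverse under online updates, a task with conditional lower bounds \cite{BNS19}. We avoid that task.

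\paragraph{Structured programs and flows.}
For minimum cost flow, the line of work that includes \cite{GLP21} led to an almost-linear time algorithm \cite{CKL22}. Programs with two nonzeros per row are treated in \cite{JKLS25}, and programs with small separators in \cite{DLY21,GS22,DGL24}. For tall matrices, \cite{BLL21} gives $\Ot(mn+n^{2.5})$, which Theorem~\ref{thm:tw} improves only when $m\ll n^{3.5-\omega}$. Sparsity is known to help for linear systems \cite{PV21} and $p$-norm regression \cite{GPV21}. We know of no earlier bound below $m^\omega$ for general sparse linear programs.

\paragraph{Rescaling and first-order methods.}
Running a first-order method on a fixed projection and then rescaling is the plan of Chubanov's algorithm \cite{C15}. There a rescaling gains a constant factor in one coordinate, whereas one of our phases gains a constant factor in the whole duality gap. Our notion of centrality is the wide neighborhood of Kojima-Mizuno-Yoshise \cite{KMY89}. The updates belong to the family of multiplicative weights and exponential multiplier methods \cite{GK95,TB93}.

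A phase can be viewed as a matrix game whose rows and columns have bounded Euclidean norm, to be solved to accuracy about $1/m$. The coordinate methods of Carmon-Jin-Sidford-Tian \cite{CJST20} solve such games in about $m^2$ time, and this suggested our bound. The dynamics we use are different and deterministic.

\paragraph{Adaptivity and randomness.}
The \Locator/\Checker{} split is taken from \cite{GLP21}, where it is credited to \cite{FMP18}. The use of dyadic time windows together with a tree of sketches follows \cite{DLY21}.

\paragraph{What remains open.}
We do not obtain $\Ot(mn+n^\omega)$ for tall programs, or the nested dissection time $\Ot(m^{\omega/2})$ for planar ones. A phase takes $\Ot(m)$ sequential steps, so we do not improve parallel depth.

\subsection{General Notation and Conventions}

Products, quotients and inequalities between vectors are entrywise, and $\one$ is the all-ones vector. Rows of $A$, and coordinates of vectors indexed by them, are denoted by $e$. For a set $E$ of rows, $M[E]$ is the restriction of a matrix or vector $M$ to those rows. Besides the four arithmetic operations and comparisons, we allow square roots and exponentials at unit cost. These are used $\Ot(m)$ times per phase.

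\subsection{Organization of Paper}

Section~\ref{sec:overview} outlines the method, and Section~\ref{sec:prelim} defines centrality and the projection. Sections~\ref{sec:checker} and~\ref{sec:locator} build the two data structures. For Theorems~\ref{thm:dense} and~\ref{thm:sparse}, both are just arrays. Section~\ref{sec:phase} contains the main argument, the analysis of one phase. Section~\ref{sec:main} proves the three theorems. The appendices contain one deferred proof and a table of variables.

\section{Overview of Approach}
\label{sec:overview}

\subsection{Overview of the Data Structures}

The vector $\xi$ of Section~\ref{sec:heuristic} has the form $Qg+r$, where $Q$ is fixed and an update to a target changes one entry of $g$ and one of $r$. We need to read entries of the time integral of $\xi$, and to find the entries that moved much during a given window of time.

If $Q$ is stored explicitly, we keep these vectors explicitly too. For small treewidth, block Gram-Schmidt along a balanced separator tree writes $Q$ as a sum of terms of rank $O(\tau)$, with each coordinate involved in $O(\log m)$ terms. An update or a read then touches $\Ot(\tau)$ numbers. Large entries are found by descending the tree with norm estimates.

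\subsection{Overview of Interior Point Method}

When the path parameter is halved, a variable can change by a factor polynomial in $m$. A Newton method must then change its weights in order to keep small slacks accurate in relative terms. We ask only for a constant \emph{additive} accuracy $\eps$ in the old scaling.

This is enough because the old point $(v,v)$ has all entries at least $1$. Mixing in an $O(\eps)$ fraction of it repairs every violation at once, and adds only $O(\eps m)$ to the gap. Some products $x_es_e$ may become large, but all are bounded below and their sum is bounded above. The next phase requires nothing more, so errors do not accumulate across phases.

\subsection{Overview of Handling of Randomness}

The rule that decides when to update a coordinate refers only to exact values. It therefore defines one deterministic run of the phase. The \Locator{} is used only to avoid testing this rule on every coordinate, and its guarantee is needed only on that one run. The outcome of a phase can be verified in linear time, which makes the algorithm Las Vegas.

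\section{Preliminaries: Centered Pairs and Projections}
\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:phase} we consider a program of the form \eqref{eq:lp} whose matrix has $N\ge4$ rows and full column rank. Section~\ref{sec:main} produces such a program with $N=O(m)$.

\subsection{Centered Pairs}

A pair $(x,s)\in\R^N\times\R^N$ is \emph{affinely feasible} if $A^\top x=b$ and $c-s\in\im A$. If in addition $x,s\ge0$, then $c^\top x$ exceeds the optimum by at most the \emph{gap} $x^\top s$.

\begin{definition}
\label{def:centered}
For $\mu>0$, an affinely feasible pair with $x,s>0$ is \emph{$\mu$-centered} if $x_es_e\ge\mu$ for every $e$, and $x^\top s\le2N\mu$.
\end{definition}

\subsection{Rescaling and Projections}

Given a $\mu$-centered pair $(x^\circ,s^\circ)$, define
\begin{equation}
D=\operatorname{diag}\bigl(\sqrt{x^\circ/s^\circ}\bigr),\qquad v=\sqrt{x^\circ s^\circ/\mu},\qquad B=DA,\qquad Q=B(B^\top B)^{-1}B^\top. \label{eq:scale}
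\end{equation}
Then $Q$ is the orthogonal projection onto $\im B$, and
\begin{equation}
v\ge\one,\qquad \|v\|_2^2\le2N. \label{eq:v}
\end{equation}
The change of variables $(x,s)\mapsto(D^{-1}x,\,Ds)/\sqrt\mu$ divides every product $x_es_e$ by $\mu$. It sends $(x^\circ,s^\circ)$ to $(v,v)$, and the set of affinely feasible pairs to
\[
\cF=\{(x,s): x-v\in\ker B^\top,\ s-v\in\im B\}.
\]
When $A$ is an incidence matrix, applying $Q$ is an electrical flow computation.

\begin{lemma}
\label{lem:basic}
\begin{enumerate}
\item Every $(x,s)\in\cF$ has $x^\top s=v^\top(x+s)-\|v\|_2^2$. In particular, the gap is an affine function on $\cF$.
\item For $z,w\in\R^N$, define
\begin{equation}
s=v+Q(z+w-2v),\qquad x=z+w-s,\qquad \xi=s-w=z-x. \label{eq:pair}
\end{equation}
Then $(x,s)\in\cF$ and $\xi=Q(z-v)-(I-Q)(w-v)$. Moreover, for every $e$,
\begin{equation}
w_e\xi_e-z_es_e=-x_es_e-\xi_e^2. \label{eq:key}
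\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is the expansion of $(x-v)^\top(s-v)=0$. For the second, $s-v\in\im B$ and $x-v=(I-Q)(z+w-2v)\in\ker B^\top$. The formula for $\xi$ follows by substituting $s$. Finally, $w_e=s_e-\xi_e$ and $z_e=x_e+\xi_e$, so
\[
w_e\xi_e-z_es_e=(s_e-\xi_e)\xi_e-(x_e+\xi_e)s_e=-x_es_e-\xi_e^2. \qedhere
\]
\end{proof}

\section{Hierarchical Projections and Checking Coordinates}
\label{sec:checker}

Both data structures work in the following setting. A matrix $Q\in\R^{N\times N}$ and a step size $\eta$ are fixed. The user changes two vectors $g,r\in\R^N$ one coordinate at a time, and occasionally takes a step. Let $\xi^{(j)}$ be the value of $Qg+r$ when step $j$ is taken, and let
\[
X^{(j)}=\eta\sum_{i=1}^j\xi^{(i)},\qquad X^{(0)}=0 .
\]
The number of operations is polynomial in $N$.

\begin{definition}
\label{def:access}
We say that $Q$ is \emph{given with access cost $\gamma$} in either of two cases.
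\begin{itemize}
\item \emph{Explicit form.} All entries of $Q$ are given, and $\gamma=N$.
\item \emph{Hierarchical form.} We are given a rooted binary tree of depth $O(\log N)$ whose leaves are the $N$ coordinates, and an expression $Q=\sum_tZ_tY_t^\top$ with one term per node $t$. The matrices $Y_t,Z_t$ have at most $\gamma$ columns and vanish outside the set $E_t$ of rows below $t$.
\end{itemize}
\end{definition}

In both cases $Q$ can be applied to a vector in $\Ot(N\gamma)$ time.

\begin{theorem}
\label{thm:checker}
If $Q$ is given with access cost $\gamma$, a deterministic data structure \Checker{} supports the following operations.
\begin{itemize}
\item $\textsc{Initialize}(Q,\eta,g,r)$. Runtime: $\Ot(N\gamma)$.
\item $\textsc{Update}(e,g_e,r_e)$ changes coordinate $e$ of $g$ and of $r$. Runtime: $\Ot(\gamma)$.
\item $\textsc{Advance}()$ takes a step. Runtime: $\Ot(\gamma)$.
\item $\textsc{Check}(e,j)$ returns $X^{(j)}_e$ exactly, for $j=0$ or any step $j$ already taken. Runtime: $\Ot(\gamma)$.
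\end{itemize}
\end{theorem}

We first show how small treewidth yields the hierarchical form, and then prove Theorem~\ref{thm:checker}.

\subsection{Hierarchical Projections}

The next lemma is a standard balancing argument, proved in Appendix~\ref{app:proofs}.

\begin{lemma}
\label{lem:tree}
Let $A$ have $N$ rows. Given a tree decomposition of its column graph with width $\tau\ge1$ and $O(N)$ bags, we can compute in $\Ot(N\tau)$ time a rooted binary tree of depth $O(\log N)$ whose leaves are the rows of $A$, with the following property. For each internal node, at most $\tau+1$ columns have a nonzero entry below both of its children.
\end{lemma}

\begin{lemma}
\label{lem:factor}
Suppose that $B$ has full column rank and the same nonzero pattern as $A$. Given the tree of Lemma~\ref{lem:tree}, the projection onto $\im B$ can be computed in hierarchical form with $\gamma=\tau+1$ in $\Ot(N\tau^{\omega-1})$ time.
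\end{lemma}

\begin{proof}
Assign each column of $B$ to the lowest node $t$ such that $E_t$ contains its support. Let $B_t$ consist of the columns assigned to $t$. They are linearly independent and supported on $E_t$, so there are at most $|E_t|$ of them. At an internal node each of them has a nonzero entry below both children. Hence $B_t$ has at most $a_t=\min(\tau+1,|E_t|)$ columns.

Going up the tree, set
\[
Y_t=B_t-\sum_{t'\text{ strictly below }t}Z_{t'}Y_{t'}^\top B_t,\qquad Z_t=Y_t(Y_t^\top Y_t)^{-1}.
\]
Nodes to which no column is assigned contribute empty matrices.

\paragraph{Correctness.}
This is block Gram-Schmidt. By induction, $Y_t$ is supported on $E_t$, and $Z_tY_t^\top$ is the orthogonal projection onto $\im Y_t$. These images are mutually orthogonal: by construction when one node lies below the other, and by disjointness of supports otherwise. The images at and below $t$ span the same space as the columns assigned to those nodes. Since the columns of $B$ are independent, $Y_t$ has full column rank, so the inverse exists. At the root we get $\sum_tZ_tY_t^\top=Q$.

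\paragraph{Runtime.}
The term for a pair $(t,t')$ involves only the rows $E_{t'}$. Cutting its two products into square blocks of side $a_{t'}$, it costs
\[
O\bigl(|E_{t'}|\,\tau\,a_{t'}^{\omega-2}\bigr)=O\bigl(|E_{t'}|\,\tau^{\omega-1}\bigr).
\]
A positive definite $a\times a$ matrix can be inverted in $O(a^\omega)$ time \cite{S69}, so $Z_t$ costs $O(|E_t|\tau^{\omega-1})$. Each node has $O(\log N)$ ancestors, and $\sum_t|E_t|=O(N\log N)$. The total is $O(N\tau^{\omega-1}\log^2N)$.
\end{proof}

\subsection{Algorithm and Proof for \textsc{Checker}}

Suppose that a vector $a$ changes only at updates, and let $a^{(i)}$ be its value at step $i$. Its \emph{running sum} at step $j$ is $\eta\sum_{i\le j}a^{(i)}$. Whenever $a$ changes, we record the current step number, the new value, and the running sum so far. The running sum is linear in $j$ between records. It can thus be evaluated at any past step with a binary search and $O(\dim a)$ operations, and taking a step requires no work.

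\begin{proof}[Proof of Theorem~\ref{thm:checker}]
In the explicit form we store $Qg+r$ and all vectors $X^{(j)}$. An update adds a multiple of one column of $Q$ and changes one further entry. A step appends one vector, and a check is a lookup.

In the hierarchical form we maintain $h_t=Y_t^\top g$ for each node $t$, with the running sums of all $h_t$ and all $r_e$. Changing $g_e$ affects only the $O(\log N)$ nodes with $e\in E_t$, and costs $\Ot(\gamma)$. Since
\[
(Qg+r)_e=r_e+\sum_{t:\,e\in E_t}Z_t[e]\,h_t,
\]
the same formula applied to the running sums gives $X^{(j)}_e$ in $\Ot(\gamma)$ time. Initialization reads every $Y_t$ once.
\end{proof}

\section{Locator for Drifting Coordinates Against Oblivious Adversaries}
\label{sec:locator}

\begin{theorem}
\label{thm:locator}
If $Q$ is given with access cost $\gamma$, a data structure \Locator{} supports \textsc{Initialize}, \textsc{Update} and \textsc{Advance} with the runtimes of Theorem~\ref{thm:checker}, and the following operation.
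\begin{itemize}
\item $\textsc{Locate}(i,j,\theta)$, for past steps $0\le i<j$ and $\theta>0$. Let $\Delta=X^{(j)}-X^{(i)}$. The operation returns a set of $O(\|\Delta\|_2^2/\theta^2)$ coordinates that includes every $e$ with $|\Delta_e|\ge\theta$. Runtime: $\Ot(\gamma(1+\|\Delta\|_2^2/\theta^2))$.
\end{itemize}
In the explicit form it is deterministic. In the hierarchical form, for any sequence of operations fixed in advance, all guarantees hold with probability at least $1-N^{-10}$.
\end{theorem}

We use the following form of the Johnson-Lindenstrauss lemma.

\begin{lemma}[\cite{A03}]
\label{lem:jl}
For every constant $C$ there is $k=O(\log N)$ with the following property. If $G\in\R^{k\times N}$ has independent uniform entries in $\{\pm1/\sqrt k\}$, then each fixed $y\in\R^N$ satisfies $\frac12\|y\|_2^2\le\|Gy\|_2^2\le\frac32\|y\|_2^2$ with probability at least $1-N^{-C}$.
\end{lemma}

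\begin{proof}[Proof of Theorem~\ref{thm:locator}]
In the explicit form we store all $X^{(j)}$ as before, and scan $\Delta$ in $O(N)$ time.

In the hierarchical form, draw $G$ as in Lemma~\ref{lem:jl} and let $G_t$ consist of its columns in $E_t$. For each node $t$ and each node $t'$ at or above $t$, compute $M_{t,t'}=G_t\,Z_{t'}[E_t]$. Maintain the vectors $h_t=Y_t^\top g$ and
\[
f_t=G_t\,r[E_t]+\sum_{t''\text{ at or below }t}M_{t'',t''}\,h_{t''},
\]
together with their running sums. Only nodes comparable with $t$ contribute to the rows $E_t$ of $Q$, so
\begin{equation}
G_t\,(Qg+r)[E_t]=f_t+\sum_{t'\text{ strictly above }t}M_{t,t'}\,h_{t'}. \label{eq:sketch}
\end{equation}
Applying \eqref{eq:sketch} to the running sums at steps $i$ and $j$ gives $G_t\,\Delta[E_t]$.

To answer \textsc{Locate}, test the root. A tested node is \emph{kept} if $\|G_t\,\Delta[E_t]\|_2^2\ge\theta^2/2$, and then its children are tested. Return the kept leaves.

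\paragraph{Correctness.}
For a fixed sequence of operations there are polynomially many vectors $\Delta[E_t]$. By a union bound, Lemma~\ref{lem:jl} holds for all of them with probability at least $1-N^{-10}$. Assume that it does. If $|\Delta_e|\ge\theta$, then every node above $e$, and $e$ itself, is kept. Conversely, a kept node has $\|\Delta[E_t]\|_2^2\ge\theta^2/3$. So there are at most $3\|\Delta\|_2^2/\theta^2$ kept leaves, and at most that many kept nodes at each depth.

\paragraph{Runtime.}
At an internal node, $M_{t,t'}$ is the sum of the corresponding matrices of the two children. All these matrices are therefore computed in $\Ot(N\gamma)$ time. Likewise $f_t$ is $M_{t,t}h_t$ plus the vectors $f$ of the two children. An update at $e$ changes $h_t$ and $f_t$ only on the path from $e$ to the root, and costs $\Ot(\gamma)$. Testing a node with \eqref{eq:sketch} costs $\Ot(\gamma)$, and $O(1+\|\Delta\|_2^2\theta^{-2}\log N)$ nodes are tested.
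\end{proof}

\section{Correctness of a Halving Phase}
\label{sec:phase}

\subsection{Algorithm and Main Theorem Statement}

We work in the rescaled coordinates of Section~\ref{sec:prelim}. The parameters are
\[
\kappa=\tfrac23,\quad \eps=\tfrac1{20},\quad T=200\lceil\ln N\rceil,\quad \eta=\frac1{1000NT},\quad K=\frac T\eta,\quad L=1+\lfloor\log_2K\rfloor,\quad \theta=\frac1{8L}.
\]
Note that $K=\Ot(N)$ is an integer, $T\ge400$, and $\ln(9NT)\le\eps T$. For the current targets $z,w>0$ we write
\[
\beta_e=\frac{\kappa}{z_e+\eps},\qquad \lambda_e=z_e+w_e+14 .
\]
We have $z_e\beta_e\le\kappa$ and $\beta_e\le40/3<14$.

The data structures hold $g=z+w-2v$ and $r=v-w$, so $Qg+r$ is the vector $\xi$ of \eqref{eq:pair}. A \emph{window} is a set of steps $(j-2^a,j]$ where $2^a$ divides $j\le K$. There are $L$ window lengths, and at most $2K$ windows. The pseudocode is in Algorithm~\ref{alg:halve}.

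\begin{algorithm}[ht]
\caption{Pseudocode for halving the path parameter with one projection.}
\label{alg:halve}
\SetKwProg{Proc}{procedure}{}{}
\Proc{$\textsc{Halve}(v,Q)$}{
$z,w\gets\one$; \ $\bar z,\bar w\gets0$; \ $\ell_e\gets0$ for all $e$.\\
Initialize \Checker{} and \Locator{} with $g=z+w-2v$ and $r=v-w$.\\
\For{$j=1,\dots,K$}{
  \textsc{Advance} both data structures.\\
  $F\gets\{e:\eta(j-\ell_e)\lambda_e\ge1/80\}$.\label{ln:timer}\\
  \For{each window $(i,j]$ ending at $j$, and each $e\in\textsc{Locate}(i,j,\theta)$}{
    \lIf{$|\textsc{Check}(e,j)-\textsc{Check}(e,i)|\ge\theta$}{add $e$ to $F$.\label{ln:drift}}
  }
  \lIf{$j=K$}{$F\gets\{1,\dots,N\}$.}
  \lFor{$e\in F$ in increasing order}{$\textsc{Refresh}(e,j)$.}
}
$\bar s\gets v+Q(\bar z+\bar w-2v)$; \ $\bar x\gets\bar z+\bar w-\bar s$.\\
\Return $x'=(10\bar x+v)/11$ and $s'=(10\bar s+v)/11$.
}
\Proc{$\textsc{Refresh}(e,j)$}{
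$d_e\gets\eta(j-\ell_e)$; \ $I_e\gets\textsc{Check}(e,j)-\textsc{Check}(e,\ell_e)$; \ $J_e\gets(\beta_e-w_e)d_e-I_e$.\\
$\bar z_e\gets\bar z_e+d_ez_e/T$; \ $\bar w_e\gets\bar w_e+d_ew_e/T$.\\
$z_e\gets z_e\exp(J_e)$; \ $w_e\gets w_e\exp(I_e)$; \ $\ell_e\gets j$.\\
Call $\textsc{Update}(e,\,z_e+w_e-2v_e,\,v_e-w_e)$ in both data structures.
}
\end{algorithm}

\begin{theorem}
\label{thm:phase}
Let $v$ and $Q$ be as in \eqref{eq:scale}, with $Q$ given with access cost $\gamma$. Then \textsc{Halve} runs in $\Ot(N\gamma)$ time and returns $(x',s')\in\cF$ such that
\begin{equation}
x',s'>0,\qquad x'_es'_e\ge\tfrac12\ \text{ for all }e,\qquad x'^\top s'\le N. \label{eq:goal}
\end{equation}
In the explicit form it is deterministic. In the hierarchical form these guarantees hold with probability at least $1-N^{-10}$.
\end{theorem}

After undoing the rescaling, \eqref{eq:goal} says that the new pair is $(\mu/2)$-centered.

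We analyze the \emph{ideal run}, in which line~\ref{ln:drift} is tested for every coordinate and every window. We return to the \Locator{} at the end of the section. Let $z^{(i)},w^{(i)},\beta^{(i)}$ be the values in force when step $i$ is taken, and let $x^{(i)},s^{(i)},\xi^{(i)}$ be obtained from them by \eqref{eq:pair}.

We use $d_e,I_e,J_e$ at all times to denote the values that a refresh of $e$ would compute at that moment. Since $z_e$ and $w_e$ are constant between refreshes and $s=w+\xi$, after step $j$ these values are
\begin{equation}
d_e=\eta(j-\ell_e),\qquad I_e=\eta\sum_{\ell_e<i\le j}\xi^{(i)}_e,\qquad J_e=\eta\sum_{\ell_e<i\le j}\bigl(\beta^{(i)}_e-s^{(i)}_e\bigr). \label{eq:pending}
\end{equation}

\subsection{Stability of the Targets}

Our potential is the total size of the targets, with the pending updates included to first order:
\[
\Psi=\sum_e\bigl(w_e(1+I_e)+z_e(1+J_e)\bigr).
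\]
Initially $\Psi=2N$. By \eqref{eq:pending} and \eqref{eq:key}, taking step $j$ changes $\Psi$ by
\begin{equation}
\eta\sum_e\bigl(w_e\xi^{(j)}_e-z_es^{(j)}_e+z_e\beta_e\bigr)\le\eta\bigl(\kappa N-x^{(j)\top}s^{(j)}-\|\xi^{(j)}\|_2^2\bigr). \label{eq:step}
\end{equation}
A refresh contributes only a second-order term.

\begin{lemma}[One refresh]
\label{lem:refresh}
Suppose that $e$ is refreshed after step $j$, and that at that moment $\lambda_ed_e\le1/40$, $|I_e|\le1/2$ and $z_ew_e\le2$. Then $z_ew_e\le2$ still holds afterwards, and $\Psi$ increases by at most
\[
\eta\sum_{\ell_e<i\le j}\Bigl(\frac1{10}+\frac1{20}\bigl(\xi^{(i)}_e\bigr)^2\Bigr),
\]
where $\ell_e$ is the step of the previous refresh, or $0$ if there was none.
\end{lemma}

\begin{proof}
We drop the subscript $e$. The product $zw$ is multiplied by $\exp(I+J)=\exp((\beta-w)d)$. If $zw\ge1$, then $w\ge1/z>\beta$ and the product does not increase. Otherwise it grows by a factor of at most $\exp(\lambda d)\le2$.

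Since $|\beta-w|\le\lambda$, we have $|J|\le\frac1{40}+\frac12\le1$. Using $\exp(a)\le1+a+a^2$ for $|a|\le1$, the increase of $\Psi$ is at most
\[
wI^2+zJ^2\le(w+2z)I^2+2z(\beta^2+w^2)d^2 .
\]
By Cauchy-Schwarz, $I^2\le d\cdot\eta\sum_i(\xi^{(i)})^2$. Also $(w+2z)d\le2\lambda d\le1/20$. This bounds the first term. For the second, $z\beta^2\le\kappa\beta\le9$ and $zw^2\le2w$, so it is at most
\[
(18+4w)d^2\le4\lambda d^2\le d/10. \qedhere
\]
\end{proof}

\begin{lemma}[Inductive bounds]
\label{lem:invariant}
In the ideal run, the following hold for every $j\le K$.
\begin{enumerate}
\item After step $j$ and before its refreshes, $\lambda_ed_e\le1/40$ and $|I_e|\le1/2$ for all $e$.
\item After these refreshes, $z_ew_e\le2$ for all $e$, and
\begin{equation}
\Psi+\eta\sum_{i\le j}\Bigl(x^{(i)\top}s^{(i)}+\tfrac12\|\xi^{(i)}\|_2^2\Bigr)\le2N+0.77\,N\eta j. \label{eq:potential}
\end{equation}
\item After these refreshes, $\Psi>0$, $\ \|z+w\|_1\le9NT$, and $\eta\sum_{i\le j}\|\xi^{(i)}\|_2^2\le6NT$.
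\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j$. The claims hold for $j=0$.

\paragraph{Item 1.}
When step $j$ is taken, $\|z+w\|_1\le9NT$ by induction. Hence $\lambda_e\le10NT$. By Lemma~\ref{lem:basic} and \eqref{eq:v},
\[
\|\xi^{(j)}\|_2\le\|z\|_2+\|w\|_2+2\|v\|_2\le10NT .
\]
So the step increases $\lambda_ed_e$ by at most $1/100$, and changes $I_e$ by at most $1/100$.

Before the step, line~\ref{ln:timer} guaranteed $\lambda_ed_e<1/80$. The first bound follows. For the second, split $(\ell_e,j-1]$ into at most $2L$ disjoint windows. Coordinate $e$ was not refreshed at the end of any of them, so $X_e$ changed by less than $\theta$ over each. Therefore $|I_e|\le2L\theta+1/100\le1/2$.

\paragraph{Item 2.}
By item 1 and induction, Lemma~\ref{lem:refresh} applies to every refresh so far. For a fixed coordinate, the ranges of steps appearing in that lemma are disjoint. All refreshes together thus increase $\Psi$ by at most $\eta\sum_{i\le j}(N/10+\|\xi^{(i)}\|_2^2/20)$. Adding \eqref{eq:step} over all steps and using $\kappa+1/10\le0.77$ gives \eqref{eq:potential}.

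\paragraph{Item 3.}
We have $|I_e|\le\frac12$ and $|J_e|\le\frac12+\frac1{40}$, so $\Psi\ge\|z+w\|_1/3>0$. By Lemma~\ref{lem:basic} and \eqref{eq:v},
\[
x^{(i)\top}s^{(i)}=v^\top(z^{(i)}+w^{(i)})-\|v\|_2^2\ge-2N .
\]
Substituting this in \eqref{eq:potential} and using $\eta j\le T$ gives
\[
\Psi+\frac\eta2\sum_{i\le j}\|\xi^{(i)}\|_2^2\le2N+2.77\,NT\le3NT .
\]
Both bounds follow.
\end{proof}

\subsection{Centrality of the Output}

\begin{lemma}
\label{lem:output}
The ideal run returns a pair in $\cF$ that satisfies \eqref{eq:goal}.
\end{lemma}

\begin{proof}
Every coordinate is refreshed after step $K$. So $\bar z$ and $\bar w$ are the averages of $z^{(i)}$ and $w^{(i)}$ over the $K$ steps. Since \eqref{eq:pair} is affine in the targets, $(\bar x,\bar s)\in\cF$ is the average of the pairs $(x^{(i)},s^{(i)})$. Then $(x',s')$ is a convex combination of $(\bar x,\bar s)$ and $(v,v)$, so it lies in $\cF$. Let $\bar\beta$ be the average of the $\beta^{(i)}$.

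\paragraph{Products.}
The targets start at $1$. By \eqref{eq:pending} and $\xi=z-x$, their final values satisfy
\[
\ln w_e=T(\bar z_e-\bar x_e),\qquad \ln z_e=T(\bar\beta_e-\bar s_e).
\]
By Lemma~\ref{lem:invariant}, both logarithms are at most $\ln(9NT)\le\eps T$. By convexity, $\bar\beta_e\ge\kappa/(\bar z_e+\eps)$. Hence
\[
\bar x_e\ge\bar z_e-\eps,\qquad \bar s_e\ge\frac{\kappa}{\bar z_e+\eps}-\eps .
\]
Since $v_e\ge1=20\eps$, we get
\[
x'_e\ge\frac{10}{11}(\bar z_e+\eps)>0,\qquad s'_e\ge\frac{10}{11}\cdot\frac{\kappa}{\bar z_e+\eps}>0,\qquad x'_es'_e\ge\frac{100}{121}\cdot\frac23>\frac12 .
\]

\paragraph{Gap.}
The gap is affine on $\cF$, so $\bar x^\top\bar s$ is the average of the gaps $x^{(i)\top}s^{(i)}$. By \eqref{eq:potential} with $j=K$ and $\Psi>0$, this average is at most $2N/T+0.77N\le0.8N$. Using affinity again,
\[
x'^\top s'=\frac{10\,\bar x^\top\bar s+\|v\|_2^2}{11}\le\frac{8N+2N}{11}\le N. \qedhere
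\]
\end{proof}

\subsection{Counting the Operations}

\begin{lemma}
\label{lem:count}
In the ideal run, $\sum_{\textnormal{windows }(i,j]}\|X^{(j)}-X^{(i)}\|_2^2/\theta^2=\Ot(N)$, and there are $\Ot(N)$ refreshes.
\end{lemma}

\begin{proof}
By Cauchy-Schwarz, each window satisfies
\[
\|X^{(j)}-X^{(i)}\|_2^2\le T\cdot\eta\sum_{i<i'\le j}\|\xi^{(i')}\|_2^2 .
\]
Windows of equal length are disjoint. By Lemma~\ref{lem:invariant}, the sum in the statement is at most $L\cdot6NT^2/\theta^2=\Ot(N)$. This sum also bounds the number of refreshes caused by line~\ref{ln:drift}.

A refresh caused by line~\ref{ln:timer} has $\lambda_ed_e\ge1/80$. The sum of $\lambda_ed_e$ over all refreshes equals
\[
\eta\sum_{i\le K}\bigl(\|z^{(i)}+w^{(i)}\|_1+14N\bigr)\le10NT^2 .
\]
So there are at most $800NT^2$ such refreshes. The last step adds at most $N$ more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
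The ideal run is determined by $v$ and $Q$, and so is its sequence of updates, steps and windows. Apply Theorem~\ref{thm:locator} to this fixed sequence, and assume that its guarantees hold.

\paragraph{Correctness.}
Suppose that the actual run agrees with the ideal run up to step $j$. The \Locator{} proposes every coordinate that would pass the test in line~\ref{ln:drift}, and the \Checker{} evaluates that test exactly. So both runs compute the same set $F$ at step $j$. By induction they agree throughout, and Lemma~\ref{lem:output} applies.

\paragraph{Runtime.}
The costs are as follows.
\begin{itemize}
\item Initialization and the final application of $Q$ take $\Ot(N\gamma)$ time.
\item The $K=\Ot(N)$ steps take $\Ot(\gamma)$ time each.
\item There are at most $2K$ calls to \textsc{Locate}. By Lemma~\ref{lem:count}, they take $\Ot(N\gamma)$ time and return $\Ot(N)$ coordinates in total. Each of these is checked in $\Ot(\gamma)$ time.
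\item There are $\Ot(N)$ refreshes, each taking $\Ot(\gamma)$ time.
\item Since $\lambda_e$ changes only at a refresh, line~\ref{ln:timer} is implemented by a priority queue with keys $\eta\ell_e+1/(80\lambda_e)$. \qedhere
\end{itemize}
\end{proof}

\section{Solving Linear Programs with Halving Phases}
\label{sec:main}

We first embed \eqref{eq:lp} in a program with a known centered pair. This is a standard big-$M$ construction, arranged to preserve sparsity and treewidth. Let $M=4mU^2/\delta$. The new program has $N=m+1+2n$ nonnegative variables $x\in\R^m$, $x_0\in\R$ and $a^+,a^-\in\R^n$:
\begin{equation}
\min\ c^\top x+M\,\one^\top(a^++a^-)\quad\text{subject to}\quad A^\top x+a^+-a^-=b,\qquad \one^\top x+x_0=(m+1)U. \label{eq:big}
\end{equation}
The rows for $a^+$ and $x_0$ form an identity matrix, so the constraint matrix has full column rank. It has $O(m)$ more nonzeros than $A$. Adding the one new column to every bag turns a tree decomposition of width $\tau$ for $A$ into one of width $\tau+1$ for \eqref{eq:big}.

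\begin{lemma}
\label{lem:init}
A $\mu_0$-centered pair for \eqref{eq:big}, with $\mu_0=6mU^2M$, can be computed in time linear in the input size. If a pair is $\mu$-centered and $2N\mu\le\delta$, then its part $x$ is a $\delta$-solution of \eqref{eq:lp}.
\end{lemma}

\begin{proof}
Let $\rho=8mU^2M$ and $p=b-UA^\top\one$, so that $\|p\|_\infty\le2mU^2$. Take
\[
x=U\one,\qquad x_0=U,\qquad a^\pm=(\rho/M)\one+\max(\pm p,0).
\]
These values satisfy the constraints. Give the first $n$ constraints the dual value $0$, and the last one the dual value $-\rho/U$. The slacks of $x_e$, $x_0$ and $a^\pm$ are then $c_e+\rho/U$, $\rho/U$ and $M$. Every product of a variable and its slack differs from $\rho$ by at most $2mU^2M=\rho/4$. So the pair is $(3\rho/4)$-centered, and $3\rho/4=\mu_0$.

For the second claim, $x^*$ extends to a feasible point of \eqref{eq:big} with $a^\pm=0$. The gap is at most $\delta$, so
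\[
c^\top x+M\,\one^\top(a^++a^-)\le c^\top x^*+\delta .
\]
In particular $c^\top x\le c^\top x^*+\delta$. Also $|c^\top x^*|\le mU^2$ and $|c^\top x|\le(m+1)U^2$. Therefore
\[
\|A^\top x-b\|_1\le\one^\top(a^++a^-)\le\frac{(2m+1)U^2+1}{M}\le\delta. \qedhere
\]
\end{proof}

The full algorithm starts from this pair and repeats the following phase until $2N\mu\le\delta$: compute $v$ and $Q$ by \eqref{eq:scale}, call \textsc{Halve}, undo the rescaling, and halve $\mu$. By Theorem~\ref{thm:phase} the pair stays $\mu$-centered. There are $O(\log(mU/\delta))$ phases, and the output is a $\delta$-solution by Lemma~\ref{lem:init}. It remains to bound the cost of one phase.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
We compute $Q$ explicitly with $O(1)$ matrix products and one inversion of a positive definite matrix, in $O(N^\omega)$ time \cite{S69}. Then \textsc{Halve} is deterministic and takes $\Ot(N^2)=O(N^\omega)$ time.
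\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
We build the tree of Lemma~\ref{lem:tree} once. In each phase, Lemma~\ref{lem:factor} gives $Q$ in hierarchical form with $\gamma=O(\tau)$, in $\Ot(N\tau^{\omega-1})$ time. We run \textsc{Halve} for at most its $\Ot(N\tau)$ time bound. Any pair that it returns lies in $\cF$ by Lemma~\ref{lem:basic}, and we test \eqref{eq:goal} in $O(N)$ time. If it does not finish or the test fails, we repeat it with fresh randomness. The expected number of repetitions is $O(1)$.
\end{proof}

For sparse programs we use the following result.

\begin{lemma}[\cite{EGGSV07}]
\label{lem:inverse}
Let $H$ be a nonsingular symmetric $N\times N$ matrix over an infinite field that can be applied to a vector with $\Ot(N)$ field operations. A Las Vegas algorithm computes $H^{-1}$ with an expected $\Ot(N^{3-\frac1{\omega-1}})$ field operations.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
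The matrix $B$ has $\Ot(N)$ nonzeros, so $B^\top B$ can be applied in $\Ot(N)$ time. Pad it with an identity block to size $N$, and invert it by Lemma~\ref{lem:inverse}. Multiplying the inverse by $B$ and $B^\top$ gives $Q$ explicitly in $\Ot(N^2)$ time. Then \textsc{Halve} takes another $\Ot(N^2)$ time.
\end{proof}

\appendix

\section{Omitted Proofs}
\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Root the tree decomposition. The support of a row is a clique in the column graph. Hence, among the topmost bags containing its columns, the deepest one contains the whole support. Attach to that bag a new leaf for the row, whose bag is the support. Then replace each bag of degree more than three by a path of copies.

The result is a tree decomposition of width $\tau$, with $O(N)$ bags and maximum degree three, in which the rows are leaves. A column that is nonzero in rows on both sides of a tree edge belongs to the bags at both ends of that edge. So there are at most $\tau+1$ such columns.

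Any subtree containing $k\ge2$ rows has an edge with at most $2k/3$ rows on each side. Otherwise, orient each edge toward its heavier side and consider a sink. Each branch at the sink has fewer than $k/3$ rows. If the sink is not a row, this accounts for fewer than $k$ rows. If it is a row, its single branch has $k-1\ge k/3$ rows. Both cases are contradictions.

Such an edge can be found in linear time. Remove it and recurse on the two sides, until each piece contains one row. The recursion tree has depth $O(\log N)$ and has the required property. Pieces at the same depth are disjoint, so the recursion takes $O(N\log N)$ time. Placing the rows takes $\Ot(N\tau)$ time.
\end{proof}

\section{Table of Variables}

\begin{center}
\begin{tabular}{|l|l|}
\hline
\textbf{Variable} & \textbf{Definition}\\ \hline
$N$ & Number of variables of the program \eqref{eq:big}\\ \hline
$\mu$ & Path parameter, halved in each phase\\ \hline
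$v$ & Common rescaled value of the primal and dual points at the start of a phase\\ \hline
$Q,\ \gamma$ & Projection used in the phase, and its access cost\\ \hline
$z,\ w$ & Primal and dual targets\\ \hline
$x,\ s$ & The pair in $\cF$ with $x+s=z+w$\\ \hline
$\xi,\ X^{(j)}$ & Residual $z-x=s-w$, and its running sum\\ \hline
$\beta_e,\ \lambda_e$ & Desired slack $\kappa/(z_e+\eps)$, and refresh rate $z_e+w_e+14$\\ \hline
$\ell_e,\ d_e$ & Step of the last refresh of $e$, and the time elapsed since\\ \hline
$I_e,\ J_e$ & Pending changes to $\ln w_e$ and $\ln z_e$\\ \hline
$T,\ \eta,\ K$ & Duration of a phase, step size, and number of steps\\ \hline
$L,\ \theta$ & Number of window lengths, and drift threshold\\ \hline
\end{tabular}
\end{center}

\end{document}
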